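\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newcommand{\Var}{\operatorname{Var}}

\begin{document}

\title{ABOUT THE FLUCTUATIONS OF THE CAVITY FREE ENERGY\\ IN THE MEAN FIELD SPIN GLASS MODEL}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Guerra showed that the mean free energy shift produced by $M$ cavity spins, and by a two-body perturbation of strength $\lambda$, has a Ces\`aro limit that is additive in $M$ and $\lambda^2$. We determine how far this factorization holds for the random shift itself, in the infinite volume limit of the Sherrington-Kirkpatrick model. It holds, up to a logarithm, for the cumulant generating function on $(-1,1)$. In nonzero field it holds sample by sample, with a bounded error. In zero field, at every temperature below the critical one, the error has exact order $(M+\lambda^2)^{1/4}$ and converges after rescaling to a universal, non-Gaussian, self-similar process. A sharp power law for the onset of disorder chaos follows.
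\end{abstract}

\section{Introduction}

The interpolation method gave the thermodynamic limit of the Sherrington-Kirkpatrick free energy \cite{GT} and its comparison with the Parisi expression \cite{G1}. Aizenman, Sims and Starr \cite{ASS} turned this comparison into a variational principle over random overlap structures, and Talagrand \cite{T1} proved the Parisi formula. In \cite{G2}, Guerra examined the overlap structure generated by the model itself. He coupled a system of $N$ spins to $M$ further spins and to a small additional interaction of strength $\lambda$, and considered the resulting shift $X_N(M,\lambda)$ of the logarithm of the partition function. His theorem states that, for generic parameters, $EX_N(M,\lambda)$ has a Ces\`aro limit of the form $Ma+\lambda^2b$. He interpreted this as a factorization of the cavity fields.

Since then, the limiting overlaps have been identified with those of a Ruelle cascade. This was done for generic mixed models by Panchenko \cite{P1}, and recently for the unperturbed Sherrington-Kirkpatrick model by Aronow and Lopatto \cite{AL1}, who also proved invariance under the one-site cavity map. Their theorem is the strongest available result on Guerra's problem. It readily removes the Ces\`aro average for fixed $M$ and $\lambda$. The Parisi measure has been described by Lopatto \cite{L1,L2}.

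Much is also known about the fluctuations of the \emph{total} free energy. They are Gaussian of order $N^{1/2}$ in nonzero field \cite{CDP}. In zero field at low temperature, large deviations were studied in \cite{PR,AL2,Pei}, and the scale $N^{1/6}$ and a limit law have been announced in \cite{O}. These statements do not determine the much smaller fluctuations of the cavity shift.

Our purpose is to replace Guerra's identity for the mean by a sharp description of the random variable. We show that the factorization extends to moments of positive and negative order, and that in nonzero field it holds pathwise with a bounded error. Our main result is that in the zero-field spin glass phase the pathwise error grows with exponent $1/4$, and has a scaling limit which does not depend on the temperature. In these results $N\to\infty$ comes first, as in \cite{G2}. For the mean we also treat the whole range $M+\lambda^2=o(N)$.

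The proofs rest on an exact decomposition of the cavity shift at an arbitrary level of the cascade. It is derived from the classical stability properties of cascades \cite{R,BS,Ar}. The link between a moment of order $\theta$ and the level $\theta$ of the order parameter is familiar from \cite{T2}, and the role of the lowest levels in zero field from \cite{PR}. Responses to small perturbations have been computed from the Parisi equation in the physics literature, for example in \cite{LMW}. We use the recent preprints \cite{AL1,L1,Pei} as inputs, in the form stated below.

Section 2 recalls the model and the results that we use, and Section 3 contains the statements. The decomposition is proved in Section 4 and applied in Sections 5 and 6. We end with some open questions.

\section{Definitions and known results for the mean field spin glass model}

Let $\tau_1,\dots,\tau_N$ be Ising spins, and let $J_{ij}$, $i<j$, be independent unit Gaussians. For $\beta>0$ and real $h$, put
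\[
\mathcal E(\tau)=N^{-3/2}\sum_{i<j\le N}J_{ij}\tau_i\tau_j,\qquad
Z_N=\sum_\tau\exp\Big(\beta N\mathcal E(\tau)+\beta h\sum_i\tau_i\Big).
\]
We write $\Omega_N$ for the Boltzmann state, $q(\tau,\tau')=N^{-1}\sum_i\tau_i\tau_i'$ for the overlap, and $\alpha=\lim N^{-1}E\log Z_N$.

Given a probability measure $\mu$ on $[0,1]$, let $x(q)=\mu([0,q])$, and let $Q(\theta)=\min\{q:x(q)\ge\theta\}$, $0<\theta\le1$, be its quantile function. The Parisi equation and its diffusion are
\begin{gather*}
\partial_qf+\tfrac{\beta^2}{2}\big(f''+x(q)f'^2\big)=0,\qquad f(1,y)=\log2\cosh y,\\
dy_q=\beta^2x(q)f'(q,y_q)\,dq+\beta\,dw_q,\qquad y_0=\beta h,
\end{gather*}
where primes on $f$ denote derivatives in $y$, and $w$ is a Brownian motion. The function $f$ is even in $y$, with $|f'|\le1$ and $0<f''\le1$. All its $y$-derivatives of positive order are bounded and jointly continuous. Under weak convergence of $\mu$, the function $f$ and these derivatives converge uniformly \cite{AC1}. Put
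\[
a=f(0,\beta h),\qquad b=\int_0^1q\,x(q)\,dq=\frac12\Big(1-\int q^2\,d\mu\Big).
\]
The Parisi formula states that $\alpha=\min_\mu(a-\beta^2b/2)$, and the minimizer is unique \cite{T1,AC2}. Unless we say otherwise, $\mu$ is this minimizer, and $q_*$ is the smallest point of its support.

Every $\mu$ determines the overlap array of a Ruelle cascade, whose finite version is recalled in Section 4. If $(U_{\ell\ell'})$ is the array for the uniform measure, the array for $\mu$ has off-diagonal entries $Q(U_{\ell\ell'})$; see \cite{BS,P1}. We set $U_{\ell\ell}=1$.

We use the following four results.

\medskip\noindent
\textbf{(K1)} \cite[Theorem 1.2]{AL1}. The overlaps of infinitely many replicas sampled from $\Omega_N$ converge in law to $(Q(U_{\ell\ell'}))_{\ell\ne\ell'}$ if $h\ne0$. If $h=0$, they converge to $(\varepsilon_\ell\varepsilon_{\ell'}Q(U_{\ell\ell'}))_{\ell\ne\ell'}$, with independent fair signs $\varepsilon_\ell$.

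\medskip\noindent
\textbf{(K2)} \cite{P2,P3}. Let $F_N(s)$ be $E\log Z_N$ with the coefficient $\beta$ of $N\mathcal E$ replaced by $s$, and with $\beta h$ kept fixed. The convex function $\lim F_N(s)/N$ has derivative $\beta b$ at $s=\beta$. Moreover, $E\Omega_N|\mathcal E-\beta b|\to0$.

\medskip\noindent
\textbf{(K3)} \cite{AC1,C,JT}. The function $\Gamma(q)=Ef'(q,y_q)^2$ equals $q$ on the support of $\mu$. Its derivative $\Gamma'=\beta^2Ef''^2$ is absolutely continuous, and $\Gamma''=\beta^4E(f'''^2-2xf''^3)$ almost everywhere. All these expectations are taken at $(q,y_q)$.

\medskip\noindent
\textbf{(K4)} If $h=0$ and $\beta\le1$, then $\mu=\delta_0$. If $h=0$ and $\beta>1$, then by \cite{L1,Pei}
\begin{equation}\label{rho}
x(q)=\rho q+o(q)\quad(q\downarrow0),\qquad
\rho=\tfrac12\beta^5f''''(0,0)^2>0,\qquad f''(0,0)=1/\beta .
\end{equation}

\section{The infinite volume limit of the cavity free energy}

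As in \cite{G2}, let $\eta_1,\eta_2,\dots$ and $\kappa$ be independent centered Gaussian fields, independent of $J$. Each $\eta_j$ has covariance $q(\tau,\tau')$, and $\kappa$ has covariance $q(\tau,\tau')^2$. Define
\[
c_j=2\cosh\beta(h+\eta_j),\qquad
X_N(M,\lambda)=\log\Omega_N\big(c_1\cdots c_Me^{\lambda\kappa}\big),\qquad L=M+\lambda^2 .
\]

The same definition makes sense for any exchangeable, positive semidefinite array $R$ with constant diagonal. Given $R$, attach to the replicas independent Gaussian families $(\eta_j^\ell)_\ell$ and $(\kappa^\ell)_\ell$, with covariances $R_{\ell\ell'}$ and $R_{\ell\ell'}^2$. By de Finetti's theorem,
\begin{equation}\label{state}
\Omega(\phi)=\lim_{n\to\infty}\frac1n\sum_{\ell\le n}\phi(\eta^\ell,\kappa^\ell)
\end{equation}
defines a random state. For the overlaps of the finite system we recover $\Omega_N$. From now on $\Omega$ is the state with $R_{\ell\ell'}=Q(U_{\ell\ell'})$ for $\ell\ne\ell'$ and $R_{\ell\ell}=1$, and
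\[
X(M,\lambda)=\log\Omega\big(c_1\cdots c_Me^{\lambda\kappa}\big).
\]

For $0<\theta<1$, with $Q=Q(\theta)$ and $z$ a unit Gaussian, define
\begin{gather*}
A(\theta)=\log E\,e^{\theta f(Q,\,\beta h+\beta\sqrt Qz)},\qquad
A(-\theta)=\log E\,e^{-\theta f(Q,\,y_Q)},\\
B(\pm\theta)=\pm\theta b+\theta\int_0^{Q}q\,(\theta-x(q))\,dq .
\end{gather*}

\begin{theorem}\label{t1}
The following statements hold for every $\beta>0$ and every $h$.

(i) As $N\to\infty$, $X_N(M,\lambda)$ converges in law to $X(M,\lambda)$, jointly for finitely many pairs $(M,\lambda)$, and with all exponential moments. Moreover, $EX(M,\lambda)=Ma+\lambda^2b$.

(ii) If $M$ and $\lambda$ depend on $N$, with $0<L=o(N)$, then $EX_N(M,\lambda)=Ma+\lambda^2b+o(L)$.

(iii) There is $C=C(\beta,h)$ such that, for all $M$, $\lambda$ and $0<|\theta|<1$,
\[
0\le\lim_{N\to\infty}\log E\Big[\Omega_N\big(c_1\cdots c_Me^{\lambda\kappa}\big)^\theta\Big]-MA(\theta)-\lambda^2B(\theta)\le C+2\log(1+L).
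\]
\end{theorem}

Since $a=\alpha+\beta^2b/2$, part (i) contains Guerra's formula. It is a direct consequence of \cite{AL1} and standard cascade computations, and we do not claim it as new. Part (ii) follows from it by interpolation. Part (iii) extends the factorization to nonzero replica number; Guerra's constants $a$ and $b$ are the slopes of $A$ and $B$ at the origin.

The next two theorems give the pathwise error of the factorization in every phase.

\begin{theorem}\label{t2}
Suppose that $h\ne0$ or $\beta\le1$. Then $\theta_*=\mu(\{q_*\})>0$. For every $M$ and $\lambda$ there is a coupling with independent unit Gaussians $z_0,\dots,z_M$ such that
\[
X(M,\lambda)=\sum_{j=1}^Mf\big(q_*,\beta h+\beta\sqrt{q_*}\,z_j\big)+\lambda q_*z_0+\lambda^2b+\Delta ,
\]
where $E\Delta=0$ and $Ee^{\theta_*|\Delta|/8}$ is bounded by an absolute constant.
\end{theorem}

\begin{theorem}\label{t3}
There is a centered continuous process $(Y(t))_{t\ge0}$, depending on no parameter, with the following properties.

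(i) Let $h=0$ and $\beta>1$, and put $S(M,\lambda)=(\beta^2M/2+\lambda^2)/\rho^2$. Let $\lambda,M_1,\dots,M_r$ depend on $n\to\infty$, with $S(M_i,\lambda)/n\to t_i$. Then
\[
n^{-1/4}\big(X(M_i,\lambda)-M_ia-\lambda^2b\big)_{i\le r}\longrightarrow\big(Y(t_i)\big)_{i\le r}
\]
in law and with all moments. In particular, with $v=EY(1)^2\in(0,\infty)$,
\begin{equation}\label{var}
\lim_{N\to\infty}\Var X_N(M,\lambda)\sim\frac v\rho\Big(\frac{\beta^2M}{2}+\lambda^2\Big)^{1/2}\qquad(L\to\infty).
\end{equation}

(ii) The process $Y$ has stationary increments and is self-similar with index $1/4$. The variable $Y(1)$ is symmetric. For all real $z$, with an absolute constant $C$,
\begin{equation}\label{mgf}
\frac{z^4}6\le\log Ee^{zY(1)}\le\frac{z^4}6+C+2\log(1+z^4).
\end{equation}
Consequently, $\log P(Y(1)>y)\sim-\frac12(3y/2)^{4/3}$ as $y\to\infty$.

(iii) At its continuity points, the distribution function of $Y(1)$ equals $\lim_{K\to\infty}P_K(0,y)$. Here $P_K$ is the bounded solution of the Burgers equation
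\begin{equation}\label{burgers}
\partial_xP+x\,\partial_y^2P+x^2(2P-1)\,\partial_yP=0\quad(0\le x\le K),\qquad P(K,y)=\frac1{1+e^{-Ky}} .
\end{equation}
\end{theorem}

Thus, in the zero-field spin glass phase, the cavity fields are far from independent at the level of fluctuations. The variance is not additive, and no sum of independent identically distributed terms approximates $X(M,0)$ in $L^2$ with an error $o(M^{1/4})$.

Theorem \ref{t3} has two consequences for the original system. For the first, all sizes are built from one infinite array $J$. For the second, let $J'$ be an independent copy of $J$, and put
\[
J^u=e^{-u/N}J+(1-e^{-2u/N})^{1/2}J'.
\]
Let $\chi_N(u)$ be the mean of $q(\tau,\tau')^2$, when $\tau$ and $\tau'$ are sampled from the Boltzmann states with couplings $J$ and $J^u$.

\begin{corollary}\label{cor}
Let $h=0$ and $\beta>1$.

(i) As $N\to\infty$ and then $n\to\infty$, the finite dimensional distributions and moments of
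\[
n^{-1/4}\big(\log Z_{N+\lfloor nt\rfloor}-\log Z_N-\lfloor nt\rfloor\alpha\big),\qquad t\ge0,
\]
converge to those of $(\beta^2/2\rho^2)^{1/4}\,Y(t)$.

(ii) The limit $\chi(u)=\lim_N\chi_N(u)$ exists for every $u>0$, and
\[
\chi(u)\sim\frac{v}{2\beta\rho}\,u^{-1/2}\qquad(u\to\infty).
\]
\end{corollary}

\section{The decomposition at a fixed level of the cascade}

We first record the continuity property which justifies our passages to the limit.

\begin{lemma}\label{cont}
Let $(G_n^\ell)_{\ell\ge1}$ be exchangeable sequences in $\mathbb R^r$ whose finite dimensional distributions converge to those of $(G^\ell)_{\ell\ge1}$. Assume that $\limsup_nEe^{p|G_n^1|}<\infty$ for every $p$. Define states $\omega_n$ and $\omega$ by empirical means, as in \eqref{state}. Then $(\log\omega_n(e^{G_{n,i}}))_{i\le r}$ converges in law to $(\log\omega(e^{G_i}))_{i\le r}$, with all exponential moments.
\end{lemma}

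\begin{proof}
The empirical mean of $e^{G_{n,i}^\ell}$ over $k$ replicas is within $C/\sqrt k$ of $\omega_n(e^{G_{n,i}})$ in $L^2$, uniformly in large $n$. The same holds for the limiting sequence. For fixed $k$ the empirical means converge in law, and $\omega(e^{G_i})>0$ almost surely. This proves convergence in law. For $|p|\ge1$, Jensen's inequality gives $E\,\omega_n(e^{G_{n,i}})^p\le Ee^{pG_{n,i}^1}$, which provides uniform integrability.
\end{proof}

We call $T$ $\theta$-stable, for $0<\theta<1$, if $Ee^{-sT}=e^{-s^\theta}$ for $s\ge0$.

\begin{lemma}\label{stable}
Let $T$ and $T'$ be $\theta$-stable, with any joint law. For $p\ge1$ and $0<\epsilon\le1/2$,
\[
\|\log T-\log T'\|_p\le C_p/\theta,\qquad
Ee^{\theta|\log T-\log T'|/4}\le C,\qquad
1\le E(T/T')^{\theta},\qquad E(T/T')^{(1-\epsilon)\theta}\le C\epsilon^{-2}.
\]
The constants do not depend on $\theta$.
\end{lemma}

\begin{proof}
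For $r<1$ we have $ET^{\theta r}=\Gamma(1-r)/\Gamma(1-\theta r)$, where $\Gamma$ now denotes Euler's function. Hence $ET^{\theta r}\le1/(1-r)$ for $0<r<1$, and $\|T^{-\theta}\|_p\le Cp$ for $p\ge1$. The second bound follows by Cauchy--Schwarz, and it implies the first. The third is Jensen's inequality, since $E\log T=E\log T'$. For the last, apply H\"older's inequality with exponents $(1-\epsilon/2)/(1-\epsilon)$ and $(2-\epsilon)/\epsilon$. Each of the two factors is at most $C/\epsilon$.
\end{proof}

In the rest of this section $\mu$ is an arbitrary probability measure on $[0,1]$, and $f,a,b,A,B,\Omega,X$ are built from it. For $0<\theta<1$, let $\Omega^\theta$ be the state \eqref{state} with
\[
R_{\ell\ell'}=Q(\theta U_{\ell\ell'})\qquad\text{for all }\ell,\ell',
\]
so that its diagonal is $Q(\theta)$. Define
\begin{equation}\label{V}
\Psi^\theta=\sum_{j\le M}f\big(Q(\theta),\beta h+\beta\eta_j\big)+\lambda\kappa+\lambda^2\int_{Q(\theta)}^1q\,x(q)\,dq,\qquad
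V(M,\lambda)=\Omega^\theta\big(e^{\theta\Psi^\theta}\big).
\end{equation}
We shall also need a Brownian version $g(t)$ of $\lambda\kappa$. It is the Gaussian field with covariance $\min(t,t')R_{\ell\ell'}^2$, and $t$ plays the role of $\lambda^2$.

\begin{proposition}\label{cut}
Fix $0<\theta<1$ and finitely many pairs $(M_i,\lambda_i)$, $i\ge1$.

(i) The vectors $(X_i)=(X(M_i,\lambda_i))$ and $(V_i)=(V(M_i,\lambda_i))$ can be coupled so that
\begin{equation}\label{dec}
X_i=\theta^{-1}\log V_i+\log T_i-\log T_0 .
\end{equation}
Each of $T_0,T_1,\dots$, taken separately, is $\theta$-stable and independent of the vector $(V_i)$.

(ii) We have $EX(M,\lambda)=Ma+\lambda^2b$ and $\log E\,V(M,\lambda)^{\pm1}=MA(\pm\theta)+\lambda^2B(\pm\theta)$.

(iii) The variable $X(0,\lambda)-\lambda^2b$ is symmetric.

These statements remain true with $g(t)$ and $t$ in place of $\lambda\kappa$ and $\lambda^2$. The process $t\mapsto\log\Omega(e^{g(t)})$ has stationary increments.
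\end{proposition}

\begin{proof}
\emph{Step 1: finite cascades.} Take a grid $0=x_0<x_1<\dots<x_{D+1}=1$ with $x_m=\theta$. Put $r_k=Q(x_{k+1})$ for $0\le k\le D$, together with $r_{-1}=0$ and $r_{D+1}=1$. In Steps 1--3 we replace $\mu$ by the measure with mass $x_{k+1}-x_k$ at $r_k$, $0\le k\le D$. This does not change $Q(\theta)=r_{m-1}$.

The cascade lives on the tree with leaves $\mathbb N^D$. The children of each vertex of depth $k-1$ carry the points of an independent Poisson process with intensity $x_ku^{-1-x_k}du$. Let $w_\gamma$ be the product of the points along the path to $\gamma$. Each vertex of depth $k\ge0$ also carries independent Gaussian marks, with variance $r_k-r_{k-1}$ for each $\eta_j$, and $r_k^2-r_{k-1}^2$ for $\kappa$. A replica chooses a leaf with probability proportional to $w$, adds the marks along its path, and adds fresh marks of depth $D+1$.

For a Lipschitz function $\Psi=\Psi_{D+1}$ of finitely many fields, define
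\[
\Psi_{k-1}=x_k^{-1}\log E_ke^{x_k\Psi_k},
\]
where $E_k$ averages the marks of depth $k$. Then
\[
\Omega(e^\Psi)=\sum_{\gamma\in\mathbb N^D}w_\gamma e^{\Psi_D(\gamma)}\Big/\sum_{\gamma\in\mathbb N^D}w_\gamma .
\]
For $\Psi=\sum_{j\le M}\log c_j+\lambda\kappa$, the recursion is the Cole--Hopf solution of the Parisi equation. It gives $E\Psi_0=Ma+\lambda^2b$. It also gives $\Psi_{m-1}=\Psi^\theta$, with the fields summed to depth $m-1$.

We use the following Poisson identity \cite{R,BS}, \cite[Chapter 2]{P1}. Let $(u_n)$ have intensity $xu^{-1-x}du$. Let $(\xi_n,\zeta_n)$ be independent copies of a pair $(\xi,\zeta)$, independent of $(u_n)$, with $\xi>0$ and $E\xi^x=1$. Then
\begin{equation}\label{poisson}
(u_n\xi_n,\zeta_n)\ \text{is the same Poisson process, with independent marks of law }E(\xi^x1_{\zeta\in\cdot}).
\end{equation}
Also, $\sum_nu_n$ is a constant multiple of an $x$-stable variable.

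\emph{Step 2: the decomposition.} For a vertex $\gamma$ of depth $k$, let
\[
\Sigma_\gamma(\Psi)=\sum_{\text{leaves }\gamma'\text{ descending from }\gamma}\frac{w_{\gamma'}}{w_\gamma}\,e^{\Psi_D(\gamma')-\Psi_k(\gamma)} .
\]
For $k<D$ this equals $\sum_nu_{\gamma n}e^{\Psi_{k+1}(\gamma n)-\Psi_k(\gamma)}\Sigma_{\gamma n}(\Psi)$, and $E_{k+1}e^{x_{k+1}(\Psi_{k+1}-\Psi_k)}=1$. Backward induction with \eqref{poisson} therefore gives the following. Conditionally on all points and marks up to depth $k$, the variables $\Sigma_\gamma(\Psi)$ of depth $k$ are independent, and each is $C_k$ times an $x_{k+1}$-stable variable. The constant $C_k$ depends only on the grid. It is finite because the $x_k$ are strictly increasing.

At the root this gives $E\log\Omega(e^\Psi)=E\Psi_0$, which is the first formula of (ii).

At depth $m-1$, stability gives
\[
\sum_{\gamma\in\mathbb N^D}w_\gamma e^{\Psi_D(\gamma)}
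=C_{m-1}\Big(\sum_{\gamma\in\mathbb N^{m-1}}w_\gamma^\theta\,e^{\theta\Psi_{m-1}(\gamma)}\Big)^{1/\theta}\,T_\Psi ,
\]
where $T_\Psi$ is $\theta$-stable conditionally on everything up to depth $m-1$. The weights $w_\gamma^\theta$ form a cascade with parameters $x_k/\theta<1$, $k\le m-1$, and its state is $\Omega^\theta$. Dividing by the same identity for $\Psi=0$ proves \eqref{dec}, simultaneously for all $i$.

\emph{Step 3: the tilted state.} Let $\Omega'=\Omega(e^\Psi\,\cdot)/\Omega(e^\Psi)$. Apply \eqref{poisson} with $\xi=e^{\Psi_k-\Psi_{k-1}}$ at each vertex, starting from the root, and relabel the children. The weights of $\Omega'$ are then those of the original cascade, and they are independent of the marks. The law of a mark of depth $k\ge1$, given its ancestors, is multiplied by $e^{x_k(\Psi_k-\Psi_{k-1})}$. This is the Bolthausen--Sznitman invariance.

For our $\Psi$, the new marks can be identified. The partial sums of the fields $\beta h+\beta\eta_j$ become independent copies of $(y_{r_k})_k$, by Girsanov's theorem. The mark of $\kappa$ at depth $k$ is shifted by $\lambda x_k(r_k^2-r_{k-1}^2)$. Marks which do not enter $\Psi$ keep their law.

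The last observation, with $\Psi=g(t)$, proves stationarity of increments. For $M=0$ the total shift of $\kappa$ is $2\lambda b$. Hence $-X(0,\lambda)=\log\Omega'(e^{-\lambda\kappa})$ has the law of $X(0,\lambda)-2\lambda^2b$, which proves (iii).

Next, $EV$ is the Gaussian average of $e^{\theta\Psi^\theta}$. This gives the formula with the plus sign in (ii). For the minus sign, note that $V^{-1}$ is the average of $e^{-\theta\Psi^\theta}$ in the state $\Omega^\theta$ tilted by $e^{\theta\Psi^\theta}$. The recursion for this cascade produces $\theta\Psi_k$, with parameters $x_k/\theta$, so its marks undergo the same change of law as above. Each spin thus contributes $A(-\theta)$ to $\log EV^{-1}$. With $Q=Q(\theta)$, the field $\kappa$ contributes
\[
\lambda^2\Big(\frac{\theta^2Q^2}{2}-2\theta\int_0^Qq\,x(q)\,dq-\theta\int_Q^1q\,x(q)\,dq\Big)=\lambda^2B(-\theta).
\]
The argument is unchanged for $g$, whose increments are independent multiples of $\kappa$.

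\emph{Step 4: general measures.} Let the mesh tend to zero, keeping $\theta$ in the grid. The quantile functions converge almost everywhere, and $f$ and $f'$ converge uniformly. The diffusions converge by Gronwall's inequality. Lemma \ref{cont} applies to both $(X_i)$ and $(\log V_i)$, and so (ii), (iii) and stationarity pass to the limit. The joint laws of all the variables in \eqref{dec} are tight. Any limit point preserves \eqref{dec}, the stable marginals and the stated independence.
\end{proof}

\section{The factorization of the mean, of the moments, and of the samples}

\begin{proof}[Proof of Theorem \ref{t1}]
(i) By (K1), the cavity fields of finitely many replicas converge in law. At $h=0$, the signs $\varepsilon_\ell$ only replace $\eta^\ell$ by $\varepsilon_\ell\eta^\ell$, which leaves $c_j$ unchanged. The claim follows from Lemma \ref{cont} and Proposition \ref{cut}(ii).

(ii) The product $Z_Ne^{X_N}$ is a partition function on $N+M$ spins, with external field $\beta h$. Let $q'$ be the overlap of the last $M$ spins. Up to an additive constant, the Gaussian part of the exponent has covariance
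\[
(\beta^2N/2+\lambda^2)q^2+\beta^2Mqq'.
\]
For the model with $N+M$ spins and coupling $s$, the corresponding expression is
\[
\frac{s^2(Nq+Mq')^2}{2(N+M)}.
\]
Choose $s^2=(\beta^2+2\lambda^2/N)(1+M/N)$. The coefficients of $q^2$ then agree, and the remaining difference is $O(L^2/N)$. Gaussian interpolation, in which additive constants cancel, gives
\[
EX_N(M,\lambda)=F_{N+M}(s)-F_N(\beta)+O(L^2/N).
\]
We have $s-\beta\sim(\beta^2M/2+\lambda^2)/(\beta N)$. By (K2) and convexity, $F_{N+M}'/N\to\beta b$ uniformly on $[\beta,s]$. Therefore
\[
EX_N(M,\lambda)=F_{N+M}(\beta)-F_N(\beta)+(\beta^2M/2+\lambda^2)b+o(L).
\]
Taking $M=1$, $\lambda=0$ and using (i), we get $F_{N+1}(\beta)-F_N(\beta)\to a-\beta^2b/2$. Summing $M$ such increments proves (ii).

(iii) By (i), the limit in the statement is $\varphi(\theta)=\log Ee^{\theta X}$. Fix $0<\theta<1$ and put $\Lambda_\pm=MA(\pm\theta)+\lambda^2B(\pm\theta)$. By \eqref{dec},
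\[
e^{\pm\theta X}=V^{\pm1}(T_1/T_0)^{\pm\theta}.
\]
Apply Lemma \ref{stable} conditionally on $V$, and use $EV^{\pm(1-\epsilon)}\le(EV^{\pm1})^{1-\epsilon}$. This gives
\begin{equation}\label{two}
\varphi(\pm\theta)\ge\Lambda_\pm,\qquad
\varphi\big(\pm(1-\epsilon)\theta\big)\le(1-\epsilon)\Lambda_\pm+\log(C\epsilon^{-2}).
\end{equation}
Jensen's inequality gives $\varphi(\pm2)\le CL$. Since $\varphi$ is convex and $\varphi(0)=0$, it is $CL$-Lipschitz on $[-1,1]$. Also $|\Lambda_\pm|\le CL$, because $A$ and $B$ are bounded. Hence
\[
\varphi(\pm\theta)\le\Lambda_\pm+C\epsilon L+\log(C\epsilon^{-2}),
\]
and it remains to take $\epsilon=1/(2+L)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
If $h=0$ and $\beta\le1$, then $\theta_*=1$. For $h\ne0$ the Parisi measure is described in \cite{L2}; we give the short argument for the atom.

Since $\Gamma(0)=f'(0,\beta h)^2>0$, (K3) gives $q_*>0$. Thus $y_{q_*}$ is a nondegenerate Gaussian. The function $f'(q_*,\cdot)$ is bounded and strictly increasing, so it is not affine, and $Ef'''(q_*,y_{q_*})^2>0$. Suppose that $\theta_*=0$. Then $x(q)\to0$ as $q\downarrow q_*$, so $\Gamma$ is strictly convex on some interval $[q_*,q_*+\delta]$. But $q_*$ is not isolated in the support, so $\Gamma(q)=q$ at infinitely many points of this interval. This is a contradiction.

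Now apply Proposition \ref{cut} with $\theta=\theta_*/2$. All entries of the array defining $\Omega^\theta$ equal $q_*$, including the diagonal. All replicas therefore carry the same fields, and $\theta^{-1}\log V=\Psi^\theta$. Since $x$ vanishes below $q_*$, this is the sum displayed in the theorem. The remainder is $\Delta=\log T_1-\log T_0$, and Lemma \ref{stable} gives the bound.
\end{proof}

\section{The scaling limit in zero external field}

We first construct $Y$ and prove its properties. We then show that it is the limit of the cavity shift.

\begin{proof}[Construction of $Y$ and proof of Theorem \ref{t3}(ii)]
Let $\Omega^U$ be the state with array $U$. It corresponds to the uniform measure, for which $x(q)=q$, $Q(\theta)=\theta$ and $b=1/3$. Define the centered processes
\[
W(t)=\log\Omega^U\big(e^{g(t)}\big)-t/3,\qquad Y_K(t)=K^{-1}W(K^4t).
\]
In the truncated state, $\theta g(t)$ has covariance $\theta^4\min(t,t')U_{\ell\ell'}^2$. Hence \eqref{dec} becomes
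\[
W(t_i)=\theta^{-1}\widetilde W(\theta^4t_i)+\log T_i-\log T_0,
\]
where $\widetilde W$ has the law of $W$.

For $K'>K$, use this with $\theta=K/K'$ and with times $K'^4t_i$. By Lemma \ref{stable}, the vectors $(Y_{K'}(t_i))_i$ and $(Y_K(t_i))_i$ can be coupled so that each coordinate differs by at most $C_p/K$ in $L^p$. Their laws are therefore Cauchy in every Wasserstein distance. The limits define the finite dimensional distributions of a centered process $Y$.

The identity $Y_K(c^4t)=cY_{cK}(t)$ gives self-similarity. Symmetry and stationarity of increments come from Proposition \ref{cut}. It follows that
\[
E|Y(t)-Y(t')|^p=|t-t'|^{p/4}E|Y(1)|^p,
\]
so $Y$ has a continuous version by Kolmogorov's criterion.

For the uniform measure, $B(\theta)-\theta b=\theta^4/6$. Let $z>0$ and $K>2z$, and apply \eqref{two} with $M=0$ and $\lambda^2=K^4$. Take $\theta=z/K$ in the lower bound, and $\theta=z/((1-\epsilon)K)$ in the upper bound. After centering, we obtain
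\[
\frac{z^4}6\le\log Ee^{zY_K(1)}\le\frac{z^4}{6(1-\epsilon)^3}+\log(C\epsilon^{-2}).
\]
Choose $\epsilon=1/(2+z^4)$ and let $K\to\infty$. The bound at $2z$ supplies uniform integrability. This proves \eqref{mgf} for $z>0$, and symmetry gives the other sign. In particular, $Y(1)$ is not constant, so $v>0$.

Finally, \eqref{mgf} gives $n^{-1}\log Ee^{n^{1/4}zY(1)}\to z^4/6$ for every $z$. By the G\"artner--Ellis theorem, $n^{-3/4}Y(1)$ satisfies a large deviation principle with speed $n$ and rate
\[
\sup_z(zy-z^4/6)=\tfrac12(3|y|/2)^{4/3}.
\]
This is the stated tail estimate.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t3}(iii)]
Apply the formula $E\log\Omega(e^\Psi)=E\Psi_0$ of Step 2 to $\Psi=\log(1+e^{g(K^4)+\xi})$, and refine the grid. In the limit,
\[
E\log\big(1+e^{W(K^4)+K^4/3+\xi}\big)=\psi(0,\xi),
\]
where $\psi$ solves the Parisi equation
\[
\partial_q\psi+K^4q\big(\partial_\xi^2\psi+q(\partial_\xi\psi)^2\big)=0,\qquad\psi(1,\xi)=\log(1+e^\xi).
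\]
Set $x=Kq$ and $P_K(x,y)=\partial_\xi\psi\big(q,Ky-K^4(1-q^3)/3\big)$. Substitution gives \eqref{burgers}, and
\[
P_K(0,y)=E\big(1+e^{-K(Y_K(1)+y)}\big)^{-1}.
\]
This is the distribution function of $-Y_K(1)+\zeta/K$, where $\zeta$ is an independent standard logistic variable. That sum converges in law to $-Y(1)$, which has the law of $Y(1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t3}(i)]
Return to the Parisi measure with $h=0$ and $\beta>1$. Fix $K>0$, and take
\[
\theta=Kn^{-1/4},\qquad d=Q(\theta).
\]
By \eqref{rho}, $Q(\theta u)/\theta\to u/\rho$ for every $0<u\le1$. In particular, $d\sim\theta/\rho$. Note also that $M_i$ and $\lambda^2$ are $O(n)$.

Let $G_i^\ell$ be the value of $\theta(\Psi^\theta-E\Psi^\theta)$, for the pair $(M_i,\lambda)$, at replica $\ell$ of $\Omega^\theta$. Thus
\[
G_i^\ell=\sum_{j\le M_i}\xi_j^\ell+\theta\lambda\kappa^\ell,\qquad
\xi_j^\ell=\theta\big(f(d,\beta\eta_j^\ell)-Ef(d,\beta\eta_j^\ell)\big).
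\]
Conditionally on $U$, the terms are centered and independent across $j$ and $\kappa$. Each $\eta_j^\ell$ has variance $d$.

Since $f$ is even and its fourth derivative is bounded,
\[
\xi_j^\ell=\tfrac12\theta\beta^2f''(d,0)\big((\eta_j^\ell)^2-d\big)+e_j^\ell,\qquad
E\big((e_j^\ell)^2\mid U\big)=O(\theta^2d^4).
\]
The conditional covariance of $(\eta_j^\ell)^2$ and $(\eta_j^{\ell'})^2$ is $2Q(\theta U_{\ell\ell'})^2$, and $f''(d,0)\to1/\beta$. Therefore
\[
E(\xi_j^\ell\xi_j^{\ell'}\mid U)=\theta^4\Big(\frac{\beta^2}{2\rho^2}U_{\ell\ell'}^2+o(1)\Big),\qquad
\theta^2E(\kappa^\ell\kappa^{\ell'}\mid U)=\theta^4\Big(\frac1{\rho^2}U_{\ell\ell'}^2+o(1)\Big).
\]
As $n\theta^4=K^4$, summation gives
\begin{equation}\label{cov}
E(G_i^\ell G_{i'}^{\ell'}\mid U)\longrightarrow K^4\min(t_i,t_{i'})\,U_{\ell\ell'}^2 .
\end{equation}

The bound $|f(d,y)-f(d,0)|\le y^2/2$ shows that $|\xi_j^\ell|\le C_Kn^{-1/2}(1+z^2)$, where $z=\eta_j^\ell/\sqrt d$ is a unit Gaussian. This has two consequences. First, $\sum_jE(\xi_j^\ell)^4\to0$. By Lyapunov's theorem, applied conditionally on $U$, and by \eqref{cov}, the finite dimensional distributions of $(G_i^\ell)$ converge to those of $(g^\ell(K^4t_i))$ for the array $U$. Second, for each real $p$ and all large $n$, we have $Ee^{p\xi_j^\ell}\le1+C_{p,K}/n$. Hence $\limsup_nEe^{pG_i^\ell}<\infty$.

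Lemma \ref{cont} now shows that
\[
\frac1K\Big(\log\Omega^\theta(e^{G_i})-E\log\Omega^\theta(e^{G_i})\Big)_{i\le r}\longrightarrow\big(Y_K(t_i)\big)_{i\le r}
\]
in law and with all moments. By \eqref{dec}, the left side can be coupled with $n^{-1/4}(X_i-EX_i)_{i\le r}$ so that the difference in coordinate $i$ is $n^{-1/4}(\log T_i-\log T_0)$. By Lemma \ref{stable}, its $L^p$ norm is at most $C_p/K$, uniformly in $n$.

Letting $n\to\infty$ and then $K\to\infty$ proves convergence to $(Y(t_i))$ in every Wasserstein distance. Formula \eqref{var} is the case $r=1$, $n=S(M,\lambda)$, combined with Theorem \ref{t1}(i).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
By Gaussian concentration, $\max_\tau|\mathcal E(\tau)|$ has exponential moments of every order, bounded uniformly in $N$. By (K2), the value of $\mathcal E$ at a replica tends to $\beta b$ in probability. We may therefore include bounded multiples of $\mathcal E$ in the exponents of Lemma \ref{cont}.

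(i) Fix $M$, and put $s=\beta\sqrt{N/(N+M)}$ and $\eta_j(\tau)=N^{-1/2}\sum_{i\le N}J_{i,N+j}\tau_i$. The interaction among the last $M$ spins is $O(N^{-1/2})$ in every $L^p$. Up to an error of that size,
\[
\log Z_{N+M}-\log Z_N=\log\Omega_N\Big(e^{(s-\beta)N\mathcal E}\prod_{j\le M}2\cosh(s\eta_j)\Big).
\]
Since $(s-\beta)N\to-\beta M/2$, the right side converges to $X(M,0)-\beta^2Mb/2$. The convergence holds with all moments, jointly for finitely many $M$. Now use $\alpha=a-\beta^2b/2$ and Theorem \ref{t3}(i).

(ii) Let $\mathcal E'$ be defined from $J'$. The difference $\delta_N=\log Z_N(J^u)-\log Z_N(J)$ equals
\[
\log\Omega_N\Big(\exp\big(\beta N(e^{-u/N}-1)\mathcal E+\beta N(1-e^{-2u/N})^{1/2}\mathcal E'\big)\Big).
\]
The first term in the exponent tends to $-\beta^2ub$. The second is Gaussian, with covariance $\beta^2uq^2+o(1)$. Thus $\delta_N$ converges, with all moments, to the centered variable $X(0,\beta\sqrt u)-\beta^2ub$.

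The Ornstein--Uhlenbeck covariance identity, used in this setting by Aspelmeier \cite{As} and Chatterjee \cite{Ch}, reads
\[
E\delta_N^2=\beta^2\int_0^ue^{-u'/N}\big(\chi_N(u')-N^{-1}\big)\,du' .
\]
By the Hermite expansion of $\log Z_N$, the integrand is the Laplace transform of a positive measure of mass at most one. These functions form a normal family on the right half-plane, and their integrals converge. Hence they converge for every $u'>0$, to a nonincreasing function $\chi$. By \eqref{var},
\[
\beta^2\int_0^u\chi(u')\,du'=\Var X(0,\beta\sqrt u)\sim\frac{v\beta}{\rho}\sqrt u .
\]
The monotone density theorem gives the stated asymptotics.
\end{proof}

\section{Outlook}

Theorems \ref{t2} and \ref{t3} describe the infinite volume structure, and we have no rate for the convergence in Theorem \ref{t1}(i). The scale $M^{1/4}$ reaches the scale $N^{1/6}$ of the total free energy \cite{O} when $M$ is of order $N^{2/3}$. This suggests that Theorem \ref{t3} remains valid throughout $1\ll M\ll N^{2/3}$, but we have not proved it. We also do not know whether the constant $v$, which is determined by \eqref{burgers}, has a closed form.

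\end{document}
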